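# Poincaré inequalities and sampling for $H$-free graphs at criticality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H$ be strictly 2-balanced, and condition $\mathbb G(n,p)$ to be $H$-free at a critical density $p=cn^{-1/d_2(H)}$. The exponential rate of this event was recently determined. We study the conditioned graph on the finer scale of total variation distance. Up to its first phase transition it satisfies, with a negligible error, the Poincaré inequality of the unconditioned random graph, with the same constant. As a result it can be sampled in polynomial time, and the probability of $H$-freeness can be estimated to within a factor $1+o(1)$. For Sidorenko graphs this covers every $c$.

For even cycles, complete bipartite graphs and hypercubes we determine the relaxation time of Glauber dynamics, even at densities polynomially above the critical one. For triangles we give polynomial-time algorithms for every $c$ except the transition point $c^*\approx4.341$. Such algorithms were previously known only for small $c$ and for large $c$.

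## 1. Introduction

How can one generate a sample of $\mathbb G(n,p)$ conditioned to be triangle-free? Jenssen, Perkins, Potukuchi and Simkin [9] gave efficient algorithms for $p=c/\sqrt n$ when $c$ is a small constant and when $c$ is a large constant. The range in between was left open. Methods based on correlation decay on trees stop at a uniqueness threshold, which for triangles is $c=\sqrt{e/2}\approx1.166$ (see [10]).

Kwan and Pham [13] recently showed that the probability of triangle-freeness has a single phase transition, much later, at $c^*\approx4.341$. Their results, and those of [11], describe the conditioned graph up to factors $\exp(o(pn^2))$. This is too coarse to control fluctuations or to produce a sample. Here we do both, up to the true phase transition, for every strictly 2-balanced graph.

### 1.1. The homogeneous phase

Fix a strictly 2-balanced graph $H$ with $k\ge3$ edges, and let $d_2(H)=(k-1)/(v(H)-2)$. Write $t(W)$ for the homomorphism density of $H$ in a graphon $W$, and put
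$$\mathcal F_\gamma(W)=\int W(1-\log W)-\gamma\,t(W),\qquad \gamma=\frac{2c^{k-1}}{|\mathrm{Aut}(H)|}.$$
By [13, Corollary 1.2], if $pn^{1/d_2(H)}\to c$ then
$$\log\mathbb P[\mathbb G(n,p)\text{ is }H\text{-free}]=-\Big(1-\max_W\mathcal F_\gamma(W)+o(1)\Big)p\binom n2. \tag{1.1}$$
Let $c_H$ be the supremum of those $c$ for which a constant graphon attains the maximum. Then $c_H>0$, $c_H=\infty$ if $H$ has the Sidorenko property, and $c_{K_3}=c^*$ [13, Proposition 1.4 and Theorems 1.5, 1.6].

Let $\mu$ be the law of $\mathbb G(n,p)$ conditioned to be $H$-free. For $G\sim\mu$ and a function $f$, define
$$\mathcal E(f)=\mathbb E\sum_{v\in E(G)}\big(f(G)-f(G-v)\big)^2,\qquad \operatorname{osc}f=\max f-\min f.$$

**Theorem 1.1.** *Fix $c<c_H$ and $K>0$. Uniformly over $p\le cn^{-1/d_2(H)}$ and all functions $f$,*
$$\operatorname{Var}f(G)\le(1+o(1))\,\mathcal E(f)+n^{-K}(\operatorname{osc}f)^2.$$

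The constant 1 is best possible. *Glauber dynamics* is the chain that repeatedly picks a uniformly random pair and resamples it from $\mu$ given all other pairs.

**Corollary 1.2.** *In the setting of Theorem 1.1, $\mu$ can be sampled to within total variation distance $n^{-K}$ using $O(n^4\log^2n)$ Glauber updates at densities at most $p$. A randomised polynomial-time algorithm estimates $\mathbb P[\mathbb G(n,p)\text{ is }H\text{-free}]$ to within a factor $1\pm n^{-K}$, with probability $1-o(1)$.*

### 1.2. Weakly norming graphs

When $t$ is convex we can drop the error term and go beyond the critical regime. Convexity holds for weakly norming graphs, which include even cycles, complete bipartite graphs and hypercubes [6].

**Theorem 1.3.** *Suppose $t$ is convex on nonnegative kernels. There is $\eta>0$ such that, for $n^{-3}\le p\le n^{\eta-1/d_2(H)}$, Glauber dynamics has relaxation time $(1+o(1))\binom n2$. In particular it mixes in $O(n^4\log n)$ steps from every initial graph.*

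### 1.3. Triangles

For triangles we can also treat the other side of the transition.

**Theorem 1.4.** *Let $H=K_3$ and $p=c/\sqrt n$, where $c\ne c^*$ is any positive constant. There are randomised polynomial-time algorithms that sample $\mu$ to within total variation distance $o(1)$, and estimate $\mathbb P[\mathbb G(n,p)\text{ is triangle-free}]$ to within a factor $1+o(1)$ with probability $1-o(1)$.*

### 1.4. Further directions

We do not treat $c=c^*$, or $c>c_H$ for graphs other than the triangle. We also do not determine when Glauber dynamics on triangle-free graphs mixes rapidly from the worst start. A natural guess for that threshold is $c\approx3.350$, where a second local optimum appears in [13].

### 1.5. Organisation of the paper

Section 2 is an overview and Section 3 contains preliminaries. Sections 4 and 5 prove the two main estimates. We deduce Theorems 1.1 and 1.3 and Corollary 1.2 in Section 6, and prove Theorem 1.4 in Section 7.

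## 2. Overview of proof ideas

We start from the Bochner identity for birth-and-death chains [1, 12]. It bounds the spectral gap using the least eigenvalue of a "conflict matrix". The least eigenvalue is also what drives the results of Chen, Chen, Yin and Zhang [4] beyond tree uniqueness. In our setting this matrix is random and is very negative for some configurations. Three steps deal with this.

First, the Bochner identity contains a nonnegative term that is usually discarded. We spend it to replace the sparse conflict matrix by a dense one: the Hessian of $t$ at the graph of pairs that can still be added. This Hessian is almost positive semidefinite whenever that graph is quasirandom.

Second, a Stein–Chen argument shows that under any slowly moving distribution, this dense graph nearly solves the Euler–Lagrange equation of $\mathcal F_\gamma$. The constant solution is isolated. So slow eigenfunctions put almost no mass on the boundary of the quasirandom region.

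Third, positive curvature on a region does not prevent it from containing several metastable states. We show instead that the chain, killed outside the region, has no eigenvalue in $[\delta,1-\delta]$. The number of small eigenvalues then cannot change as $p$ increases, and it starts at one.

The passage from a Poincaré inequality with an error term to a sampler is by simulated annealing, as in Huang, Mohanty, Rajaraman and Wu [8]. Related uses of burn-in and metastability appear in [7, 2]. For $c>c^*$ we follow the scheme of [9], which samples a vertex partition, then the edges inside its parts, then the edges across. The work there is to justify this scheme all the way down to $c^*$.

## 3. Preliminaries

### 3.1. Setup

Let $V=E(K_n)$ and $N=|V|$. Graphs are subsets $S\subseteq V$, and copies of $H$ are $k$-sets $e\subseteq V$. With $\lambda=p/(1-p)$ we have $\mu(S)\propto\lambda^{|S|}$ on $H$-free graphs.

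A set $T$ is *addable* if $T\cap S=\emptyset$ and $S\cup T$ is $H$-free. Let $A=A(S)$ be the set of addable pairs. For every function $F$,
$$\mathbb E[\mathbf 1_{T\subseteq S}F(S)]=\lambda^{|T|}\,\mathbb E[\mathbf 1_{T\text{ addable}}F(S\cup T)]. \tag{3.1}$$
Put $\partial_vf(S)=f(S+v)-f(S)$ if $v\in A(S)$, and $\partial_vf(S)=0$ otherwise. Define
$$\Gamma f=\lambda\sum_v(\partial_vf)^2,\qquad Lf(S)=\lambda\sum_v\partial_vf(S)-\sum_{v\in S}\partial_vf(S-v).$$
Then $L$ is self-adjoint and $\mathcal E(f)=\mathbb E\,\Gamma f=-\mathbb E[fLf]$. Glauber dynamics has transition operator $I+L/((1+\lambda)N)$.

Let $\lambda_0=n^{-1/d_2(H)}$. Let $\Delta_j$ be the largest number of copies containing $j$ given pairs. Let $\Delta^*$ be the largest number of $(k-1)$-sets that complete each of two given pairs to a copy. By [13, Proposition 6.1], and since $d_2(H)>1$, there is $a\in(0,1/2]$ with
$$\Delta_1\lambda_0^{k-1}=O(1),\qquad \Delta_j\lambda_0^{k-j},\ \ \Delta^*\lambda_0^{k-1},\ \ \lambda_0,\ \ \frac1{\lambda_0n}=O(n^{-a})\quad(2\le j<k). \tag{3.2}$$

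Fix $\eta>0$ sufficiently small in terms of $H$. We always assume $\lambda\le\bar\lambda:=n^{2\eta}\lambda_0$. The notation $\tilde O$ hides factors $n^{C\eta}$ with $C=C(H)$. A quantity is *negligible* if it is $O(n^{-K})$ for every $K$. All estimates are uniform in $\lambda$ over the stated ranges.

### 3.2. Typical graphs

A copy $e$ is *entangled* in $S$ if some copy $e'\neq e$ has $|e\cap e'|\ge2$ and $e'\setminus e\subseteq S$. Let $Y_v(S)$ be $\bar\lambda^{k-1}$ times the number of such pairs $(e,e')$ with $v\in e$. For $J\subseteq V$, let
$$X_{J,j}(S)=\bar\lambda^{k-|J|-j}\,\#\{(e,T):J\subseteq e,\ T\subseteq(e\setminus J)\cap S,\ |T|=j\}.$$
Call $S$ *typical* if, even after adding any $k$ pairs to it,
$$|S|=\tilde O(\lambda_0N),\qquad X_{\{v\},j}=\tilde O(1),\qquad X_{\{u,v\},j}=\tilde O(n^{-a})\ \ (j\le k-3),\qquad Y_v=\tilde O(n^{-a})$$
for all distinct $u,v$. The hidden factors are fixed by the next proof. Subgraphs of typical graphs are typical. The bound on $X_{\{v\},k-2}$ shows:

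$$\text{adding at most $k$ pairs to a typical $S$ changes $A(S)$ in $\tilde O(1/\lambda_0)$ pairs.} \tag{3.3}$$

**Lemma 3.1.** *Let $F\sim\mathbb G(n,\bar\lambda)$. Except with negligible probability, $F\cup B$ is typical whenever $|B|\le2$.*

*Proof.* Each quantity above has the form $X(S)=\sum_Tw(T)\mathbf 1_{T\subseteq S}$, with $w\ge0$ and $|T|\le k$. Put
$$M=\max_{B'\subseteq V}\sum_{T\supseteq B'}w(T)\bar\lambda^{|T\setminus B'|}.$$
Expanding $X^m$ and summing over one factor at a time gives $\mathbb EX(F\cup B)^m\le(2^{km+|B|}M)^m$. So, except with negligible probability, $X(F\cup B)\le n^\eta M$ for all $|B|\le k+2$.

For $|S|$ and $X_{J,j}$, the required bound on $M$ is immediate from (3.2). For $Y_v$, fix $j=|e\cap e'|$ and $b=|B'|$. If $j+b<k$, choosing $e$ and then $e'$ gives a contribution
$$O(\Delta_1\bar\lambda^{k-1}\cdot\Delta_{j+b}\bar\lambda^{k-j-b})=\tilde O(n^{-a}).$$
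If $j+b=k$, choose $e'$ first. The number of pairs $(e,e')$ is $O(\Delta_{b+1}\Delta_j)$ when $v\in e'$. When $v\notin e'$, it is $O(\Delta_b\Delta_{j+1})$ if $b\ge2$ and at most $\Delta^*$ if $b=1$. Each of these, multiplied by $\bar\lambda^{k-1}$, is $\tilde O(n^{-a})$. ∎

Call $f$ *tame* if $\mathbb Ef^2=1$, $\mathcal E(f)\le1$, and the measure $\nu=f^2\mu$ gives negligible mass to atypical graphs. By (3.1), atypical $S$ then contribute negligibly to any expectation bounded by polynomially many terms $n^{O(1)}\lambda^{|T|}\mathbf 1_{T\text{ addable}}f(S\cup T)^2$. We use this without further comment.

**Lemma 3.2.** *If $Q\ge0$, $(-L+Q)f=\theta f$, $\theta\le1$ and $\mathbb Ef^2=1$, then $f$ is tame.*

*Proof.* Clearly $\mathcal E(f)\le\theta$. Let $P_\tau=e^{\tau L}$. The Feynman–Kac formula gives $|f|\le e^\tau P_\tau|f|$. By Jensen's inequality and reversibility,
$$\nu(\text{atypical})\le e^{2\tau}\max_SP_\tau(S,\text{atypical}).$$
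Run the chain with deletion clocks of rate 1 and insertion clocks of rate $\lambda$. At time $\tau$ the graph lies in $F\cup B$, where $F$ is dominated by $\mathbb G(n,\bar\lambda)$ and $B$ is the set of pairs whose deletion clock has not rung. We have $\mathbb P[|B|\ge3]\le N^3e^{-3\tau}$. Take $\tau$ to be an arbitrarily large multiple of $\log n$ and apply Lemma 3.1. ∎

### 3.3. Graphons near a constant

Write $t'(U)$ for the $L^2$-gradient of $t$, and $t''_U(X)$ for its second derivative at $U$ in the direction of a symmetric kernel $X$. Put
$$\xi(U)=\min_{u\in[0,1]}\|U-u\|_{\rm op}.$$
This is a convex function of $U$. Let $s=s(\gamma)$ be the constant with $\log s=-\gamma ks^{k-1}$, so that $s=e^{-\gamma t'(s)}$.

**Lemma 3.3.** *For every graphon $U$ we have $t''_U(X)\ge-k^3\xi(U)\|X\|_2^2$.*

*Proof.* The quantity $t''_U(X)$ is a sum of $k(k-1)$ integrals. Each has $X$ on two edges $g,g'$ of $H$ and $U$ on the rest. If $g,g'$ are disjoint, replace $U$ by the constant $u$ on all other edges. If they share a vertex $x$, do so only on the edges avoiding $x$. The resulting integral is nonnegative: it is $u^{k-2}(\int X)^2$ in the first case, and a nonnegative weighted average of $(\int X(x,y)\,dy)^2$ in the second.

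To bound the error in one replacement, fix all variables except the two ends of the replaced edge. No other factor depends on both ends, and neither end lies in both $g$ and $g'$. The definition of the operator norm, followed by Cauchy–Schwarz in the remaining variables, bounds the error by $\|U-u\|_{\rm op}\|X\|_2^2$. ∎

**Lemma 3.4.** *Suppose $\|U-e^{-\gamma t'(U)}\|_{\rm op}\le\zeta$ and $\gamma k^3(\xi(U)+\zeta)\le1/2$. Then $\xi(U)\le\zeta+k\sqrt{2\gamma\zeta}$.*

*Proof.* Let $W=e^{-\gamma t'(U)}$. Replacing one edge at a time gives $\|t'(U)-t'(W)\|_1\le k^2\zeta$. Apply Lemma 3.3 along the segment from $s$ to $W$:
$$\|W-s\|_2^2\le\langle\log W-\log s,W-s\rangle\le-\gamma\langle t'(W)-t'(s),W-s\rangle+\gamma k^2\zeta\le\tfrac12\|W-s\|_2^2+\gamma k^2\zeta.$$
The claim follows. ∎

From now on $U=U(S)$ is the step graphon of $A(S)$, $\xi=\xi(U(S))$, and $\gamma=2(\lambda/\lambda_0)^{k-1}/|\mathrm{Aut}(H)|$.

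## 4. Curvature

Define
$$\mathcal Bf(S)=\lambda^k\sum_{e\subseteq A(S)}\ \sum_{u\ne v\in e}\partial_uf\,\partial_vf.$$
Let $X$ be the step kernel of $(\partial_vf)_v$. Non-injective maps contribute a relative error $O(1/n)$, so
$$\Gamma f=\tfrac12\lambda n^2\|X\|_2^2,\qquad \mathcal Bf=\tfrac12\lambda n^2\gamma\,\big(t''_U(X)+O(\|X\|_2^2/n)\big).$$
By Lemma 3.3,
$$\mathcal Bf\ge-(\gamma k^3\xi+o(1))\,\Gamma f,\qquad\text{and}\qquad\mathcal Bf\ge-o(1)\,\Gamma f\ \text{ if $t$ is convex}. \tag{4.1}$$

**Proposition 4.1.** *If $f$ is tame, then $\mathbb E(Lf)^2\ge\mathcal E(f)+\mathbb E\,\mathcal Bf-o(1)$.*

*Proof.* Write $\omega_v=\partial_vf$. Say that distinct $u,v\in A(S)$ are *compatible* if $\{u,v\}$ is addable, and that they *conflict* otherwise.

*Step 1: The Bochner identity.* For $v\in A(S)$,
$$-\partial_vLf=\omega_v+\sum_{u\in S}\partial_u\partial_vf(S-u)-\lambda\sum_{u\in A(S+v)}\partial_u\partial_vf(S)+\lambda\sum_{u\in A(S)\setminus A(S+v)}\omega_u.$$
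Multiply by $\lambda\omega_v$, sum over $v$, take expectations, and apply (3.1) to the second term. This gives
$$\mathbb E(Lf)^2=(1+\lambda)\mathcal E(f)+\mathcal H+\mathcal C, \tag{4.2}$$
where
$$\mathcal H=\lambda^2\,\mathbb E\sum_{u,v\text{ compatible}}(\partial_u\partial_vf)^2,\qquad\mathcal C=\lambda^2\,\mathbb E\sum_{u,v\text{ conflict}}\omega_u\omega_v.$$
It suffices to prove $|\mathcal C-\mathbb E\mathcal Bf|\le o(1)(1+\mathcal H)$.

*Step 2: Rewriting the conflict term.* Let $m_S(u,v)$ count the copies $e\ni u,v$ with $e\setminus\{u,v\}\subseteq S$. Two addable pairs conflict exactly when $m_S(u,v)\ge1$. Below, sums run over triples $(e,u,v)$ with $u\ne v\in e$, and $T=e\setminus\{u,v\}$. By (3.1),
$$\mathcal C=\lambda^k\sum\mathbb E\left[\mathbf 1_{T+u,\,T+v\text{ addable}}\frac{\omega_u(S\cup T)\,\omega_v(S\cup T)}{m_{S\cup T}(u,v)}\right].$$
The indicator implies $e\subseteq A(S)$. Conversely, if $e\subseteq A(S)$ is not entangled, then the indicator and the denominator both equal 1.

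Put $\delta_u=\mathbf 1_{T+u\text{ addable}}(\omega_u(S\cup T)-\omega_u(S))$, and define $\delta_v$ likewise. The integrand above differs from $\mathbf 1_{e\subseteq A}\omega_u\omega_v$ by at most
$$|\omega_u\delta_v|+|\omega_v\delta_u|+|\delta_u\delta_v|+\mathbf 1_{e\text{ entangled}}|\omega_u\omega_v|.$$

*Step 3: Error estimates.* The bounds on $\Delta_1$ and $Y_u$ give
$$\lambda^k\sum\mathbb E\,\omega_u^2=\tilde O(1),\qquad\lambda^k\sum\mathbb E[\mathbf 1_{e\text{ entangled}}\,\omega_u^2]=\tilde O(n^{-a}).$$
To bound $\delta_u$, order $T$ as $w_1,\dots,w_{k-2}$ and telescope:
$$\delta_u=\sum_j\partial_{w_j}\partial_uf(S+w_1+\dots+w_{j-1})$$
whenever $T+u$ is addable. Square, and apply (3.1) backwards to $\{w_1,\dots,w_{j-1}\}$. We get
$$\lambda^k\sum\mathbb E\,\delta_u^2\le O(1)\sum_{j=1}^{k-2}\lambda^2\,\mathbb E\sum_{u,w\text{ compatible}}(\partial_w\partial_uf)^2X_{\{u,w\},j-1}\le\tilde O(n^{-a})(1+\mathcal H).$$
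Cauchy–Schwarz now gives $|\mathcal C-\mathbb E\mathcal Bf|\le\tilde O(n^{-a/2})(1+\mathcal H)$. ∎

## 5. The fixed-point equation

**Proposition 5.1.** *Let $\lambda=\Theta(\lambda_0)$, let $f$ be tame, and let $\nu=f^2\mu$. For every fixed $\zeta>0$,*
$$\nu\big(\|U-e^{-\gamma t'(U)}\|_{\rm op}>\zeta\big)=\tilde O(n^{-a}).$$

*Proof.* Let $B_v$ count the copies $e\ni v$ with $e-v\subseteq S$, and put
$$h_v=\lambda^{k-1}\#\{e\ni v:e-v\subseteq A\}.$$
Then $h_v=O(1)$, and $h_v$ is within $O(1/n)$ of the value of $\gamma t'(U)$ at $v$.

Let $R$ be the symmetric $n\times n$ matrix with zero diagonal and entries $R_v=\mathbf 1_{v\in A}-e^{-h_v}$. Let $\Phi_v=(R^3)_v/n^2$, so $|\Phi_v|\le1$. We have $\|R\|_{\rm op}^4\le\operatorname{tr}R^4=2n^2\sum_v\Phi_vR_v$. By Markov's inequality it suffices to prove
$$\mathbb E_\nu\sum_v\Phi_vR_v=\tilde O(n^{-a})N. \tag{5.1}$$

Pairs $v\in S$ contribute only $\tilde O(\lambda_0N)$ to the sums below, so we ignore them. Any other pair lies in $A$ exactly when $B_v=0$. Integration by parts gives
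$$\mathbf 1_{B=0}-e^{-h}=\int_0^1(hy^B-By^{B-1})e^{-hy}\,dy.$$
Fix $y\in(0,1]$ and set $\varphi_v=\Phi_ve^{-yh_v}$. We must compare $\mathbb E_\nu\sum\varphi_vB_vy^{B_v-1}$ with $\mathbb E_\nu\sum\varphi_vh_vy^{B_v}$.

Sum over pairs $(e,v)$ with $v\in e$, and write $T=e-v$. By (3.1), the two quantities are respectively
$$\lambda^{k-1}\sum\mathbb E\big[\mathbf 1_{T\text{ addable}}\,(f^2\varphi_vy^{B_v-1})(S\cup T)\big]\quad\text{and}\quad\lambda^{k-1}\sum\mathbb E\big[\mathbf 1_{T\subseteq A}\,(f^2\varphi_vy^{B_v})(S)\big].$$
We pass from the first to the second in three steps.

*Replacing $f(S\cup T)$ by $f(S)$.* Telescoping as in Proposition 4.1, now using the bound on $X_{\{w\},j}$, gives
$$\Xi^2:=\lambda^{k-1}\sum\mathbb E\big[\mathbf 1_{T\text{ addable}}(f(S\cup T)-f(S))^2\big]=\tilde O(1/\lambda).$$
By Cauchy–Schwarz, the replacement costs $\Xi^2+O(\Xi\sqrt N)=\tilde O(n^{-1/2})N$.

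*Discarding entangled copies.* This costs $O(\mathbb E_\nu\sum_vY_v)=\tilde O(n^{-a})N$. If $e$ is not entangled, then $T$ is addable exactly when $T\subseteq A$. In that case $B_v(S\cup T)=B_v(S)+1$.

*Replacing $\varphi_v(S\cup T)$ by $\varphi_v(S)$.* By (3.3), adding $T$ to a typical graph changes each $h_u$ by
$$\tilde O(\lambda_0^{-1}\lambda^{k-1}\Delta_2)=\tilde O(n^{-a}).$$
A changed pair of $A$ lies on $O(n)$ of the $n^2$ walks counted by $\Phi_v$. So $\varphi_v$ changes by $\tilde O(n^{-a}+1/(\lambda_0n))=\tilde O(n^{-a})$.

This proves (5.1). ∎

## 6. Poincaré inequalities

### 6.1. Counting small eigenvalues

Fix $\delta\in(0,1/2)$, and take $n$ large.

**Lemma 6.1.** *Suppose $\mathcal Bf\ge-(\delta/2)\Gamma f$ pointwise, for all $f$ and all $\lambda\le\lambda_1$. Then the spectral gap of $-L$ exceeds $1-\delta$ for all $\lambda\le\lambda_1$.*

*Proof.* If $\lambda\le n^{-3}$, then (4.2) gives $\mathbb E(Lf)^2\ge(1-\lambda N)\mathcal E(f)$, and the claim follows. In general, Lemma 3.2 and Proposition 4.1 show that an eigenvalue $\theta\le1$ satisfies $\theta^2\ge(1-\delta/2)\theta-o(1)$. So no eigenvalue lies in $[\delta,1-\delta]$. The second eigenvalue is continuous in $\lambda$, and hence stays above $1-\delta$. ∎

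*Proof of Theorem 1.3.* By (4.1) and Lemma 6.1, the gap of $-L$ is at least $1-o(1)$.

For the converse, take $f=\sum_{v\in S}\epsilon_v$ with independent random signs $\epsilon_v$. Then $\mathcal E(f)=\mathbb E|S|$, while the average of $\operatorname{Var}f$ over the signs is at least $(1-\lambda)\mathbb E|S|$. So the gap is at most $1+o(1)$. This example also shows that the constant in Theorem 1.1 is optimal.

The mixing bound follows because $\log(1/\min\mu)=O(N\log n)$. ∎

**Proposition 6.2.** *For every $c_1>0$ there are $c_0,\varepsilon>0$ such that, for all $\lambda\le c_1\lambda_0$ and all $f$,*
$$(1-\delta)\operatorname{Var}f\le\mathcal E(f)+\mu(\xi>\varepsilon)(\operatorname{osc}f)^2.$$
*The last term can be omitted if $\lambda\le c_0\lambda_0$.*

*Proof.* Since $\xi\le1$, (4.1) and Lemma 6.1 give the last assertion for small $c_0$.

Let $\gamma_1$ be the value of $\gamma$ at $\lambda=c_1\lambda_0$. Put $\varepsilon=\delta/(12k^3\gamma_1)$ and $Q=\mathbf 1_{\xi>\varepsilon}$. Note that $Q$ does not depend on $\lambda$. We claim that $-L+Q$ has no eigenvalue in $[\delta,1-\delta]$ when $c_0\lambda_0\le\lambda\le c_1\lambda_0$.

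Suppose $f$ is a normalised eigenfunction with such an eigenvalue $\theta$. It is tame, so Proposition 5.1 and Lemma 3.4 give
$$\nu(\varepsilon/2\le\xi\le5\varepsilon)=\tilde O(n^{-a}). \tag{6.1}$$
Let $\chi$ be the function of $\xi$ that is 0 below $2\varepsilon$, is 1 above $3\varepsilon$, and is linear in between. Test the eigenvalue equation against $\chi^2f$. Since $Q=1$ on the support of $\chi$,
$$\mathcal E(\chi f)+(1-\theta)\mathbb E[\chi^2f^2]=\lambda\,\mathbb E\sum_{v\in A}(\partial_v\chi)^2f(S)f(S+v). \tag{6.2}$$

For typical $S$, (3.3) gives $(\partial_v\xi)^2=\tilde O(1/(\lambda_0n^2))$. Also, $\partial_v\chi\ne0$ only if both $S$ and $S+v$ lie in the event in (6.1). Bound $f(S)f(S+v)$ by $f(S)^2+f(S+v)^2$. For the second term, use (3.1) and $|S|=\tilde O(\lambda_0N)$. The right side of (6.2) is then $\tilde O(1)$ times the probability in (6.1), up to a negligible error. So it is $o(1)$.

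It follows that
$$\mathbb E[Qf^2]=o(1),\qquad\mathbb E[\mathbf 1_{\xi>4\varepsilon}\Gamma f]\le\mathcal E(\chi f)+o(1)=o(1).$$
Hence $\mathbb E(Lf)^2=\theta^2+o(1)$ and $\mathcal E(f)=\theta-o(1)$. By (4.1), $\mathbb E\mathcal Bf\ge-\delta\theta/3-o(1)$. Proposition 4.1 now gives $\theta^2\ge(1-\delta/3)\theta-o(1)$, a contradiction. This proves the claim.

At $\lambda=c_0\lambda_0$, the second eigenvalue of $-L+Q$ is at least that of $-L$, so it exceeds $1-\delta$. By the claim and continuity, this remains true up to $c_1\lambda_0$.

Finally, the principal eigenfunction of $-L+Q$ is positive. So for any $f$ there is $\alpha\in[\min f,\max f]$ such that $f-\alpha$ is orthogonal to it. Then
$$(1-\delta)\operatorname{Var}f\le(1-\delta)\mathbb E(f-\alpha)^2\le\mathcal E(f)+\mathbb E[Q(f-\alpha)^2],$$
which gives the result. ∎

### 6.2. Quasirandomness below the transition

Theorem 1.1 follows from Proposition 6.2 and the next result, on letting $\delta\to0$.

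**Proposition 6.3.** *Fix $0<c_0<c_1<c_H$ and $\varepsilon>0$. For $c_0\lambda_0\le\lambda\le c_1\lambda_0$, the probability $\mu(\xi>\varepsilon)$ is negligible.*

*Proof. Step 1: Stability of the maximiser.* Put $\mathrm{KL}(W)=\int(W\log(W/s)-W+s)$, and note that $\mathrm{KL}(W)\ge\frac12\|W-s\|_2^2$. Direct computation gives
$$\mathcal F_\gamma(s)-\mathcal F_\gamma(W)=\mathrm{KL}(W)+\gamma\big(t(W)-t(s)-\langle t'(s),W-s\rangle\big). \tag{6.3}$$
After substituting $W=sW'$ and dividing by $s$, the right side is a nonnegative entropy term in $W'$, plus $\gamma s^{k-1}$ times a functional of $W'$ alone.

As $\gamma$ increases, so do $\gamma s^{k-1}$ and the range $[0,1/s]$ of $W'$. The expression is nonnegative at some parameter beyond $c_1$ for which a constant is optimal. Comparing with that parameter, we find a constant $\kappa>0$ such that (6.3) is at least $\kappa\,\mathrm{KL}(W)$.

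Suppose $W$ vanishes on a set of measure $\beta\le2\alpha$, where $\alpha$ is small. We claim
$$\mathcal F_\gamma(s)-\mathcal F_\gamma(W)\ge(1-O(\sqrt\alpha))s\beta. \tag{6.4}$$
This is clear if $\mathrm{KL}(W)\ge2\alpha/\kappa$. Otherwise $\xi(W)=O(\sqrt\alpha)$. Then Lemma 3.3 shows that (6.3) is at least $(1-O(\sqrt\alpha))\mathrm{KL}(W)$, and $\mathrm{KL}(W)\ge s\beta$.

*Step 2: The graph $S$ is quasirandom.* For $V'\subseteq V$, let $Z(V')=\sum\lambda^{|S|}$, summed over $H$-free $S\subseteq V'$. By (1.1),
$$\log Z(V)=\lambda N(\mathcal F_\gamma(s)+o(1)).$$
If $|V'|\ge N/2$, we may apply [13, Theorem 1.12], with $L=0$, to the hypergraph of copies inside $V'$. It gives
$$\log Z(V')\le\lambda N\big(\max\{\mathcal F_\gamma(W):W\text{ vanishes off }V'\}+o(1)\big).$$

Fix $B\subseteq V$, and let $B'$ contain each element of $B$ independently with probability $\alpha$. Except with probability $e^{-\Omega(N)}$ we have $|B'|=\alpha|B|\pm\alpha^2N$. By (6.4),
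$$\mathbb E(1-\alpha)^{|S\cap B|}=\mathbb E_{B'}\frac{Z(V\setminus B')}{Z(V)}\le\exp\big(-\alpha s\lambda|B|+(O(\alpha^{3/2})+o(1))\lambda N\big).$$
The derivative of $\lambda\mathcal F_\gamma(s)$ with respect to $\log\lambda$ is $\lambda s$. So applying (1.1) at $\lambda(1+\alpha)$ gives
$$\mathbb E(1+\alpha)^{|S|}=\exp\big((\alpha s+O(\alpha^2)+o(1))\lambda N\big).$$
Apply Markov's inequality to $B$, to its complement, and to $|S|$. For each fixed $\zeta>0$, we get $|S\cap B|=s\lambda|B|\pm\zeta\lambda N$ except with probability $e^{-\Omega(\lambda N)}$. Since $\lambda N\gg n$, a union bound shows that $\|S/\lambda-s\|_\square\le\zeta$ except with negligible probability. Here $S$ is viewed as a step kernel.

*Step 3: Transfer to $A(S)$.* Let $\Phi=(U-s)^3$ be the operator cube, and put
$$z=\frac1{\lambda N}\Big(\sum_{v\in S}\Phi_v-\lambda\sum_{v\in A}\Phi_v\Big).$$
For typical $S$ we have $|z|=\tilde O(1)$. By (3.3), adding a pair changes $z$ and each $\Phi_v$ by $\tilde O(n^{-a})$. By (3.1), for each fixed $m$,
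$$\mathbb Ez^{2m}=\frac1N\mathbb E\sum_{v\in A}\partial_v(\Phi_vz^{2m-1})\le\tilde O(n^{-a})\,\mathbb E\big(|z|+\tilde O(n^{-a})\big)^{2m-2}+\text{negligible}.$$
Hence $\mathbb Ez^{2m}=O_m(n^{-am/2})$. So $|z|\le\zeta$ except with negligible probability.

The kernel $\Phi(x,y)$ is an average of products $\phi(x)\psi(y)$ with $|\phi|,|\psi|\le1$. Therefore
$$\xi^4\le\langle U-s,\Phi\rangle\le4\|S/\lambda-s\|_\square+|z|+O(1/n).$$
Take $\zeta$ small in terms of $\varepsilon$. ∎

### 6.3. Annealing

*Proof of Corollary 1.2.* Start from the empty graph at $\lambda=n^{-K-3}$. Increase $\lambda$ to its target value by factors of at most $1+1/N$. This takes $O(N\log n)$ stages. (If the target is below the starting value, output the empty graph.)

The density $g$ of each measure with respect to the next lies in $[0,e]$, and so do its images under the Glauber operator $P$. Since $P$ is positive semidefinite,
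$$\operatorname{Var}(Pg)\le\operatorname{Var}g-\frac{\mathcal E(g)}{(1+\lambda)N}.$$
By Theorem 1.1, $O(K'N\log n)$ updates reduce the variance to $O(n^{-K'})$. Total variation errors add over the stages, so taking $K'$ large gives the sampler.

Each ratio of consecutive partition functions is the expectation of a random variable in $[1,e]$. Polynomially many samples estimate all these ratios to the required accuracy. ∎

## 7. Triangles beyond the transition

By Corollary 1.2, it remains to prove Theorem 1.4 for $c>c^*$. In this range $c^2>18.7$. Put $D=\lambda n$ and $\rho=1/(25c^2)$, and note that $\lambda D=c^2+o(1)$.

A bipartition $P$ of the vertices is *balanced* if both parts have size at least $0.49n$. Let $\mathcal I_P$ be the set of triangle-free graphs in which every vertex has at most $\rho D$ neighbours in its own part. We show that these sets cover almost all of $\mu$, and then sample from each of them.

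### 7.1. The maximisers

**Lemma 7.1.** *For every maximiser $W$ of $\mathcal F_\gamma$, there is a partition of $[0,1]$ into two sets of measure at most $0.507$ such that, almost everywhere, $W\le e^{-0.48c^2}$ within the parts and $W\ge0.98$ between them.*

*Proof.* By [13, Section 1.1.5 and Appendix B], $\max\mathcal F_\gamma$ is differentiable at $\gamma=c^2/3$. Moreover, one maximiser has two equal blocks, with inside value $r_1$ and cross value $r_2$, where for some $h\ge9.39$,
$$r_2=\exp\frac{-2he^{-h}}{(1-e^{-h})^2},\qquad r_1=r_2e^{-h},\qquad c^2=\frac{2h}{(r_2-r_1)^2}.$$
Write $W_x=W(x,\cdot)$, $d(x)=\int W_x$ and $K(x,y)=\langle W_x,W_y\rangle$. Every maximiser satisfies $W=e^{-c^2K}$ [13, Lemma 7.6].

The derivative of the maximum determines $\tau=t(W)$. Since $\int W\log(1/W)=c^2\tau$, the maximum value then determines $m=\int W$. So $m=(r_1+r_2)/2$ and $\tau\le r_1$. With $\beta=1/2-m+2\tau$, this gives
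$$\beta\le10^{-3},\qquad c^2\beta\le0.02,\qquad c^2\tau\le0.002.$$

Stationarity under reweighting the vertices shows that $2d(x)+\int W_x\log(1/W_x)$ is constant. Its value is $2m+c^2\tau\in[0.998,1.002]$. By Jensen's inequality, $0.31\le d(x)\le0.501$.

The average over $z$ of $\langle W_z,WW_z\rangle+\langle1-W_z,W(1-W_z)\rangle$ is $2\tau+m-2\int d^2\le\beta$. Choose a good $z$ and split each point in the proportions $W_z:1-W_z$. This gives a partition $I_1\cup I_2$ whose inside mass is at most $\beta$. Consequently $0.46\le|I_i|\le0.54$ and $\int_{I_1\times I_2}(1-W)\le\beta$.

Fix $x$ and put $b_i=\int_{I_i}W_x$. Assume $b_2\ge b_1$, the other case being symmetric, so $b_2\ge0.155$. For $y\in I_1$ we have $K(x,y)\ge b_2-\int_{I_2}(1-W_y)$. By convexity,
$$b_1\le0.54e^{-c^2b_2}+\beta/b_2.$$
One application gives $b_1\le0.04$, hence $b_2\ge0.27$. A second gives $c^2b_1\le0.14$. For $y\in I_2$ we have $K(x,y)\le b_1+\int_{I_2}W_y$, so
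$$\int_{I_2}(1-W_x)\le c^2(0.54b_1+\beta)\le0.1.$$
Classify the points $x$ according to which $b_i$ is larger. Within each class, $K\ge0.26$.

Now suppose $K\ge q$ within the classes. Then $W\le e^{-qc^2}$ within them, so $W\ge w:=1-1.002c^2e^{-qc^2}$ between them. Each class therefore has measure at most $0.501/w$, and $K\ge w^2(1-0.501/w)$ within the classes. Iterating takes $q$ through $0.26,\,0.30,\,0.40,\,0.48$, with $w\ge0.989$ at the last step. ∎

### 7.2. Every vertex chooses a side

Call a partition $(V_1,V_2)$ of a graph *good* if the graph has maximum degree at most $1.01D$, both parts have size at least $0.492n$, and all disjoint sets $J,J'$ satisfy:

- $e(J,J')\ge0.98\lambda|J||J'|-o(\lambda n^2)$ if they lie in different parts;
- $e(J,J')\le e^{-0.47c^2}\lambda|J||J'|+o(\lambda n^2)$ if they lie in the same part.

Two good partitions agree, up to order, on all but $o(n)$ vertices.

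By [11, Theorem 1.5], if $G\sim\mu$ then with high probability $G/p$ is within cut distance $o(1)$ of a maximiser. Also, $\mu$ is dominated by $\mathbb G(n,p)$. So by Lemma 7.1, with high probability $G$ has a good partition. Given $G-x$, the neighbourhood of $x$ follows the hard-core model on $G-x$ with fugacity $\lambda$.

**Lemma 7.2.** *Let $J$ be a hard-core sample with fugacity $\lambda$ on a graph with a good partition. With probability $1-e^{-\Omega(D)}$ there is $i$ such that $|J\cap V_i|\le\rho D$ and $|N(J)\triangle V_i|\le0.08n$.*

*Proof.* Let $\sigma n$ be the size of the larger part. Harris' inequality, applied to subsets of that part, shows that the partition function is at least $e^{(\sigma-0.0005)D}$. By domination we may assume $|J|\le2D$.

Fix a small $\epsilon>0$. We claim that for $b\le2$, all but an $e^{-\omega(D)}$ fraction of the $bD$-subsets of one part leave at most $(\sigma e^{-0.97c^2b}+\epsilon)n$ vertices of the other part uncovered. To see this, expose a random subset one vertex at a time. While the uncovered set has size at least $\epsilon n$, all but $o(n)$ choices cover a $0.975\lambda$ fraction of it. The probability of $\Omega(D)$ exceptional choices is $e^{-\omega(D)}$, which proves the claim. The total weight of all vertex sets is at most $e^D$, so we may ignore the exceptional subsets.

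Let $J$ meet the two parts in $b_1D\le b_2D$ vertices. The $bD$-subsets of an $xn$-set have total weight at most $e^{Db(1+\log(x/b))}\le e^{Dx}$. We rule out three cases, each of total weight less than $e^{(\sigma-0.0006)D}$.

*Case $\rho\le b_1\le1/4$.* Put $y=0.97c^2b_1\ge0.0388$. It suffices to check
$$b_1(1+\log(0.51/b_1))+0.001<\tfrac12(1-e^{-y}).$$
For $y\ge2.2$, the left side is below $0.43$ and the right side is above $0.44$. Otherwise use $b_1\le y/18.1$ and divide by $y$. On $[0.0388,0.3]$, $[0.3,1]$ and $[1,2.2]$, the left side is at most $0.39$, $0.25$ and $0.18$. The right side is at least $0.43$, $0.31$ and $0.20$.

*Case $b_1\ge1/4$.* At most $0.006n$ vertices are uncovered, and the exponent is at most $0.51+b_2(1+\log(0.006/b_2))<0$.

*Case $b_1\le\rho$ and $b_2\le0.2$.* The exponent is at most $0.41$.

So $b_1\le\rho$ and $b_2\ge0.2$. Let $V_i$ be the part containing $b_1D$ vertices of $J$. At most $0.02n$ of its vertices are uncovered. In the other part, $J\cap V_i$ covers at most $1.01\rho D^2\le0.041n$ vertices. Inside edges cover at most $0.01n$ more, by domination and Bernstein's inequality. ∎

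**Lemma 7.3.** *With high probability, $G\sim\mu$ lies in $\mathcal I_P$ for some balanced $P$.*

*Proof.* Apply Lemma 7.2 to each $x$, using a good partition chosen as a function of $G-x$. Fix a good partition $P_0$ of $G$. With high probability, every second neighbourhood $N(N(x))$ is within $0.08n+o(n)$ of a part of $P_0$.

Declare $x,y$ equivalent if their second neighbourhoods differ in at most $n/2$ vertices. This is an equivalence relation, and defines a partition $P(G)$. Deleting a vertex changes each second neighbourhood in $O(D)$ vertices. So $P(G-x)$ is the restriction of $P(G)$.

All but $o(n)$ vertices have inside degree at most $e^{-0.47c^2}D$ in $P_0$. Hence all but $o(n)$ vertices send at most $0.01n$ walks of length two to the opposite part. For these vertices, the second neighbourhood is close to their own part. Thus $P(G)$ agrees with $P_0$ up to $o(n)$ vertices, and is good.

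Apply Lemma 7.2 again to each $x$, now with the partition $P(G-x)$. It shows that $x$ has at most $\rho D$ neighbours in its own class. ∎

### 7.3. Sampling for a fixed partition

Fix a balanced $P$, and consider graphs in $\mathcal I_P$. Give cross edges weight $\lambda$ and inside edges weight $\lambda'\le\lambda$.

Given the graph $I$ of inside edges, the cross edges follow a hard-core model $\pi_I$. In this model $xz$ and $yz$ are *linked* when $xy\in I$. Its maximum degree $\Delta$ satisfies $\lambda(\Delta+2)\le0.081$, so Glauber dynamics samples it in polynomial time.

For an inside pair $e\notin I$, let $a_e(I)$ be the ratio of the partition functions of $\pi_{I+e}$ and $\pi_I$. This is the $\pi_I$-probability that the ends of $e$ have no common neighbour across $P$. Add the links of $e$ one at a time. At each step, the two ends of the new link are both occupied with probability at least $0.83\lambda^2$. Hence
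$$a_e(I)\le a_*:=e^{-0.4c^2}.$$

**Lemma 7.4.** *For every inside pair $e'\notin I$,*
$$\sum_{e\notin I+e'}|\log a_e(I+e')-\log a_e(I)|\le1.2n^2\lambda^3.$$

*Proof.* Telescope over the links $\ell$ of $e$ and $\ell'$ of $e'$. Each term is $1+o(1)$ times the covariance, in an intermediate hard-core model, of the events that $\ell$ and $\ell'$ are fully occupied.

Let $\iota(u)$ be the sum of $\lambda^{\text{length}}$ over walks from $\ell'$ to $u$ in the link graph of $I+e+e'$. By Dobrushin's comparison theorem [5, Theorem 8.20], conditioning on $\ell'$ changes the occupation probability of $u$ by at most $\iota(u)$. The same holds after also conditioning on another occupied site. So for $\ell=\{u,v\}$ the covariance is at most $\lambda^3(\iota(u)+\iota(v))$ in absolute value.

Fix $\ell'$ and sum over $(e,\ell)$. Each site $u$ lies in fewer than $n$ possible links. So walks avoiding the links of $e$ contribute at most $2n/(1-0.081)$. In any other walk, the first link of $e$ determines $e$, and the endpoint then determines $\ell$. These walks contribute $O(n\lambda)$. Finally, there are at most $0.51n$ choices of $\ell'$. ∎

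Consider the following chain on $I$. Pick a uniformly random inside pair $e$.

- If $e\in I$, delete it with probability $1/(1+\lambda)$.
- Otherwise, sample cross edges from $\pi_I$. If adding $e$ would keep the graph in $\mathcal I_P$, add it with probability $\lambda'/(1+\lambda)$.

This chain is reversible with respect to the marginal law of $I$.

Run one copy from the empty graph and one from stationarity. Each is dominated at all times by a random graph of density $\lambda a_*$, and $0.51a_*<\rho/2$. So for polynomially many steps, except with negligible probability, neither copy comes within one of the degree cap.

Away from the cap we use path coupling [3], through subgraphs of the two current states. A disagreement disappears at rate at least 1, in units where deletions have rate 1. By Lemma 7.4, and allowing for inside triangles, it creates new disagreements at rate at most
$$\lambda a_*(1.2n^2\lambda^3+2\rho D)\le1.2c^4a_*+0.08a_*+o(1)<1/4.$$
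Thus $O(n^2\log n)$ steps give any prescribed polynomial accuracy. Annealing $\lambda'$ from 0 to $\lambda$, as in Section 6.3, estimates $Z_P=\sum_{G\in\mathcal I_P}\lambda^{|G|}$.

*Proof of Theorem 1.4.* The value $Z_P$ depends only on the part sizes. So we can choose a balanced $P$ with probability approximately proportional to $Z_P$, and then sample $G\in\mathcal I_P$. By Lemma 7.3, it remains to show that with high probability this $G$ lies in no other $\mathcal I_{P'}$. The output is then within $o(1)$ of $\mu$, and the sum of $Z_P$ over unordered partitions approximates the partition function.

Given $I$, reveal the cross pairs at a vertex one at a time. Until $0.35D$ of them are occupied, at most $0.015n$ are blocked by those already revealed. Every other pair is occupied with conditional probability at least $0.9\lambda$. So with high probability all cross degrees are at least $0.35D$.

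The cross edges are dominated by a random bipartite graph of density $p$. By the expander mixing lemma, with high probability every set $J$ with $|J|\le n/2$ spans at most $(1/8+o(1))D|J|$ cross edges. So more than $\rho D|J|$ cross edges leave each nonempty such $J$.

Any other partition $P'$ arises from $P$ by switching the sides of such a set $J$. All cross edges leaving $J$ then become inside edges. Hence some vertex of $J$ violates the degree cap, and $G\notin\mathcal I_{P'}$. ∎
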